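\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\one{\mathbf 1}
\newcommand\op{\mathrm{op}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\dist{dist}

\begin{document}
\title[Non-linear Schr\"odinger lattices with phase noise]
{Non-linear Schr\"odinger lattices with phase noise:\\
dispersion and normal diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
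We consider the discrete non-linear Schr\"odinger equation on $\Z^d$ with a
bounded ergodic potential and a mass-preserving white noise acting on the
phases. We prove that every wave packet of finite mass spreads diffusively:
almost surely, its rescaled density converges to a Gaussian law whose
covariance does not depend on the non-linearity. This holds in every
dimension, for every polynomial non-linearity and for every positive noise
strength, with no smallness condition on the initial datum. We also obtain
the asymptotics of the mean square displacement and, in dimension at least
three, almost sure scattering.
\end{abstract}

\maketitle

\section*{Introduction}

The spreading of a wave packet on a lattice is a basic test of how disorder,
interaction and noise compete. Disorder tends to trap the wave. Interaction
may release it, by coupling the localized modes, or trap it more firmly, by
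shifting the frequency of the occupied sites. Noise destroys the coherence on
which both kinds of trapping rely.

The simplest equation containing the three effects is
\begin{equation}\label{e:model}
i\,d\psi_t(x)=(H\psi_t)(x)\,dt+F\bigl(|\psi_t(x)|^2\bigr)\psi_t(x)\,dt
+\sigma\psi_t(x)\circ dW_t(x),\qquad x\in\Z^d,
\end{equation}
where $H$ is a discrete Schr\"odinger operator and the $W(x)$ are independent
Brownian motions. The main example is the cubic equation, $F(s)=gs$. The mass
$\sum_x|\psi_t(x)|^2$ is conserved, and the question is how it is distributed
in space at large times.

D'Errico \emph{et al.}~\cite{DE} studied this competition in a Bose--Einstein
condensate on a quasi-periodic lattice with broadband noise. They predicted a
crossover, at large times, to normal diffusion governed by the noise alone.
Their simulations show the crossover, and show normal diffusion even for
self-trapped initial states. The purpose of this paper is to prove this
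prediction for equation~\eqref{e:model}.

\subsection*{Linear and non-linear lattice models}
For $F=0$, equation~\eqref{e:model} is the model of Haken and
Strobl~\cite{HS}. The averaged density matrix solves a closed equation, from
which Ovchinnikov and \'Erikhman~\cite{OE} and Madhukar and Post~\cite{MP}
derived diffusion. Central limit theorems for the averaged density under
Markovian noise were proved in Kang and Schenker~\cite{KS} and, with a static
potential, in Schenker~\cite{Sch} and Schenker, Tilocco and Zhang~\cite{STZ}.
Disordered Lindblad equations are treated in Fr\"ohlich and
Schenker~\cite{FS}, and the hydrodynamic limit of the linear chain with phase
noise in Letizia~\cite{Le}. All these works concern linear equations.

For $\sigma=0$ and $F\neq0$ the picture is very different. There are
localized periodic solutions, called breathers (MacKay and Aubry~\cite{MA}),
and a packet of large amplitude cannot spread completely (Kopidakis \emph{et
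al.}~\cite{KKFA}). In disordered chains, simulations show subdiffusive
spreading (see Flach, Krimer and Skokos~\cite{FKS}).

When noise and non-linearity are both present, the destruction of breathers
has been observed numerically, for instance in Ebrahimi, Drossel and
Just~\cite{EDJ}. We know of no earlier proof of diffusion
for~\eqref{e:model} with $F\neq0$, in any dimension, nor of a proof that
large solutions decay.

\subsection*{Results of the paper}
We allow any dimension $d\geq1$, any $\sigma>0$, any real polynomial $F$ and
any $\psi_0\in\ell^2(\Z^d)$.

The main result is Theorem~\ref{thm:clt}. If the static potential is bounded
and ergodic, then almost surely, for all bounded continuous $g$,
\[
\lim_{t\to\infty}\sum_xg\Bigl(\frac x{\sqrt t}\Bigr)|\psi_t(x)|^2
=\|\psi_0\|^2\int g\,d\mathcal N(0,\Sigma).
\]
The matrix $\Sigma$ is positive definite and depends neither on $F$ nor on
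$\psi_0$. No average is taken, over the noise or over the disorder. If the
datum has a finite second moment, the mean square displacement divided by $t$
converges in $L^1$ to $\|\psi_0\|^2\tr\Sigma$.

The other results hold for every bounded potential.
Theorem~\ref{thm:decay} states that the mean density is $O(t^{-d/2})$ and
that the solution tends uniformly to zero almost surely, at a polynomial
rate. Theorem~\ref{thm:transport} bounds the transport of mass by $\sqrt t$.
Theorem~\ref{thm:scattering} shows that for $d\geq3$ the law of the solution
on the whole time axis is equivalent to that of the linear equation, and that
the solution scatters.

\subsection*{Method and plan of the paper}
Section~\ref{s:model} sets up the equation. Section~\ref{s:linear} proves the
decay of the $k$-particle density matrices of the linear equation. It
combines the method of Nash~\cite{Na,CKS} with a hypocoercive estimate, as
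was done for kinetic equations in Bouin \emph{et al.}~\cite{BDMMS}.

For the non-linear equation these matrices solve an infinite hierarchy, which
is the subject of Section~\ref{s:hierarchy}. In the Hilbert--Schmidt norm,
the non-linear term at level $k$ lies in the subspace damped by the noise,
and its size is bounded by the \emph{dissipation} at the higher levels. As a
result, any weak polynomial decay of the solution improves to the optimal
decay of the whole hierarchy. Energy and entropy estimates along a hierarchy
are familiar in kinetic theory (see Lacker~\cite{La}, B\'ejar-L\'opez
\emph{et al.}~\cite{BBJS} and Miller~\cite{Mi}). Here the coupling is not
small, and we close the estimate through the overlap of two independent
copies of the solution.

Section~\ref{s:girsanov} provides the weak decay for large data. The
non-linearity acts in the same direction as the noise, so Girsanov's theorem
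removes it on finite time intervals. This device was used for conservative
shell models by Barbato, Flandoli and Morandin~\cite{BFM} and by Barbato and
Morandin~\cite{BM}. For the cubic equation in dimensions one and two the
change of measure is singular on the infinite time interval. We therefore use
it only to reach a state of small amplitude, from which a stopped version of
the hierarchy takes over.

Section~\ref{s:transport} adds weights to the hierarchy and obtains the
diffusive upper bound. Section~\ref{s:homog} identifies $\Sigma$ through a
random walk among symmetric conductances, for which we quote a homogenization
theorem of Faggionato~\cite{Fa}. Section~\ref{s:clt} proves the central limit
theorem, and Section~\ref{s:appl} treats scattering and the standard
examples.

\section{The model and pathwise bounds}\label{s:model}

Let $U:\Z^d\to\R$ be bounded, and let
\[
(H\psi)(x)=-\sum_{|y-x|=1}\psi(y)+U(x)\psi(x),
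\qquad F(s)=\sum_{j=1}^pg_js^j,\qquad\gamma=\sigma^2>0,
\]
with real coefficients $g_j$. Let $(W(x))_{x\in\Z^d}$ be independent standard
real Brownian motions, with filtration $(\mathcal F_t)$. The symbols $\PP$
and $\E$ refer to the noise only. The norm of $\ell^2$ is written
$\|\cdot\|$, and functions are identified with multiplication operators.

The substitution $u_t=e^{i\sigma W_t}\psi_t$ turns~\eqref{e:model} into
\[
i\partial_tu_t=e^{i\sigma W_t}He^{-i\sigma W_t}u_t+F(|u_t|^2)u_t .
\]
This is an ordinary differential equation in $\ell^2(\Z^d)$ whose vector
field is continuous, locally Lipschitz in $u$, and preserves the norm. Hence
each $\psi_0\in\ell^2$ gives a unique global solution, which is a Markov
process with continuous paths. Multiplying $\psi$ by a constant only changes
the $g_j$, so \emph{we assume from now on that $\|\psi_0\|=1$}. We put
\[
n_t(x)=|\psi_t(x)|^2,\qquad V_t(x)=F(n_t(x)),
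\qquad\text{so that }|V_t|\leq Cn_t .
\]
Constants $C,c>0$ may depend on $d$, $\sigma$, $F$, $\|U\|_\infty$ and on the
exponents and test functions in a statement. They never depend on $\psi_0$.

The same substitution defines the unitary propagator $S(t,s)$ of the equation
\begin{equation}\label{e:test}
i\,d\varphi_t=(H+V_t)\varphi_t\,dt+\sigma\varphi_t\circ dW_t,
\end{equation}
in which $V$ is the potential generated by $\psi$. In particular
$\psi_t=S(t,s)\psi_s$. Conditionally on $\mathcal F_s$, the pair
$(\psi_{s+t},S(s+t,s))_{t\geq0}$ has the law of $(\psi_t,S(t,0))_{t\geq0}$
with datum $\psi_s$. When $F=0$ the propagator is denoted by $S_0(t,s)$.

\begin{lemma}\label{l:pathwise}
The following bounds hold for every realization of the noise.
\begin{enumerate}[\hspace{1em}\it i.]
\item $\|n_t\|_\infty\leq e^{4d|t-s|}\|n_s\|_\infty$.
\item For each $t$ there is a deterministic function $b_t$ such that
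$n_t\leq b_t$ and $\sum_xb_t(x)\leq C(1+t)^d$.
\item Let $\varphi$ be a unit vector supported in a set $B$, and let
$r=1+\dist(\cdot,B)$. Then $\|r^mS(t,0)\varphi\|\leq C(1+t)^m$ for all
$m\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A solution of~\eqref{e:test} satisfies
$\partial_t|\varphi_t(x)|^2=\sum_{|y-x|=1}j_t(x,y)$, where $j_t$ is
antisymmetric and $|j_t(x,y)|\leq2|\varphi_t(x)||\varphi_t(y)|$. This gives
\emph{i}. It also gives, for bounded $w$,
\begin{equation}\label{e:flux}
\Bigl|\frac d{dt}\sum_xw(x)|\varphi_t(x)|^2\Bigr|
\leq\sum_x|\varphi_t(x)|^2\sum_{|y-x|=1}|w(y)-w(x)| .
\end{equation}
With $w=e^{-|\cdot-z|/(1+t)}$, Gronwall's lemma on $[0,t]$ yields
$n_t(z)\leq C\sum_xe^{-|x-z|/(1+t)}n_0(x)$, which proves \emph{ii}. With
$w=(r\wedge R)^{2m}$, Jensen's inequality shows that
$y(t)=\sum w|\varphi_t|^2$ satisfies $y'\leq Cy^{1-1/(2m)}$. Since $y(0)=1$,
we obtain \emph{iii} by letting $R\to\infty$.
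\end{proof}

We write $\psi\psi^*$ for the operator with kernel
$\psi(x)\overline{\psi(y)}$. Since
$\|n_t\|_\infty^{k+1}\leq\sum_xb_t(x)n_t(x)^k$, for every event $E$ we have
\begin{equation}\label{e:sup}
\E\bigl[\one_E\|n_t\|_\infty^{k+1}\bigr]
\leq C(1+t)^d\,\bigl\|\E\bigl[\one_E(\psi_t\psi_t^*)^{\otimes k}\bigr]\bigr\|_\op .
\end{equation}

\section{Closed equations for the linear system}\label{s:linear}

We work with Hilbert--Schmidt operators on $\ell^2((\Z^d)^k)$, identified
with their kernels. Their norm is denoted by $\|\cdot\|_2$.

\begin{definition}
For $x,y\in(\Z^d)^k$ we write $x\sim y$ if $y$ is a rearrangement of
$x=(x_1,\dots,x_k)$. Every kernel has the orthogonal decomposition
\[
A=A^\circ+A^\perp,\qquad A^\circ(x,y)=A(x,y)\one_{x\sim y}.
\]
Let $\Pi$ be the orthogonal projection on the functions that are invariant
under rearrangements. We call $A$ \emph{bosonic} if $A=\Pi A\Pi$.
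\end{definition}

Let $H_k$ be the sum of $k$ copies of $H$, one acting on each variable. Let
$\kappa_z(x)$ be the number of indices $j$ with $x_j=z$, and put
\[
\Lambda_k(x,y)=\frac\gamma2\sum_z\bigl(\kappa_z(x)-\kappa_z(y)\bigr)^2,
\qquad L_kA=-i[H_k,A]-\Lambda_kA,
\]
where the last product is entrywise. By It\^o's formula, the semigroup
$T_k(t)=e^{tL_k}$ is
\[
T_k(t)A=\E\bigl[S_0(t,0)^{\otimes k}A\,(S_0(t,0)^{\otimes k})^*\bigr].
\]
It therefore preserves positivity, the trace and the bosonic property, and it
contracts the operator norm. The function $\Lambda_k$ vanishes for $x\sim y$
and lies in $[\gamma,\gamma k^2]$ otherwise, so
\begin{equation}\label{e:diss}
\re\langle A,L_kA\rangle\leq-\gamma\|A^\perp\|_2^2 .
\end{equation}
The adjoint semigroup $T_k^*$ is obtained by changing the sign of $H$. All
the statements of this section apply to it as well.

\begin{lemma}\label{l:kato}
For every $A$ we have
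$2\gamma\int_0^\infty\|(T_k(t)A)^\perp\|_2^2\,dt\leq\|A\|_2^2$. If
$N_u=N_u^\perp$ for all $u$, then
\[
\Bigl\|\int_s^tT_k(t-u)N_u\,du\Bigr\|_2^2
\leq\frac1{2\gamma}\int_s^t\|N_u\|_2^2\,du .
\]
\end{lemma}

\begin{proof}
The first bound is the integral of~\eqref{e:diss}. The integral $Z_t$ in the
second one solves $Z'=L_kZ+N$ with $Z_s=0$, and
\[
\frac d{dt}\|Z\|_2^2\leq-2\gamma\|Z^\perp\|_2^2+2\|Z^\perp\|_2\|N\|_2
\leq\frac{\|N\|_2^2}{2\gamma}.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:nash}
Let $\Gamma$ be bosonic and positive, and let $A$ be bosonic and
self-adjoint. Then
\[
\|T_k(t)\Gamma\|_2\leq C(1+t)^{-kd/4}\tr\Gamma,\qquad
\|T_k(t)A\|_\op\leq C(1+t)^{-kd/4}\|A\|_2 .
\]
\end{proposition}

\begin{proof}
Assume $\tr\Gamma=1$. Put $\Gamma_t=T_k(t)\Gamma$, $G_t=\Gamma_t^\circ$,
$O_t=\Gamma_t^\perp$ and $a(t)=\|\Gamma_t\|_2^2\leq1$. If $\#x$ is the number
of distinct rearrangements of $x$, then $\Pi(x,y)=\one_{x\sim y}/\#x$. Hence
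$G_t=h_t\Pi$, where the function $h_t(x)=\#x\cdot\Gamma_t(x,x)$ is
non-negative, invariant under rearrangements, and has sum at most $k!$. As
$\Pi$ commutes with $H_k$ and with $h_t$,
\[
[H_k,G_t](x,y)=(H_k\Pi)(x,y)\bigl(h_t(y)-h_t(x)\bigr).
\]
This vanishes if $x\sim y$. If $x,y$ are nearest neighbours in $\Z^{dk}$,
then $x\not\sim y$, and $|(H_k\Pi)(x,y)|\geq1/k!$ because all the
off-diagonal entries of $H_k$ have the same sign. Thus, with $\nabla$ the
discrete gradient,
\begin{equation}\label{e:grad}
\|\nabla h_t\|\leq C\|[H_k,G_t]\|_2 .
\end{equation}

The two components of $\Gamma_t$ satisfy
\[
G'=-i[H_k,O]^\circ,\qquad O'=-i[H_k,G]-i[H_k,O]^\perp-\Lambda_kO .
\]
Fix $t$ and let $\delta=\int_t^{t+1}\|O_s\|_2^2\,ds$, so that
$2\gamma\delta\leq a(t)-a(t+1)$. The first equation gives
$\|G_s-G_t\|_2\leq C\sqrt\delta$ for $s\in[t,t+1]$. Integrate the second one
against a smooth bump of integral one supported in $(t,t+1)$, and move the
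time derivative onto the bump. This gives
$\|[H_k,G_t]\|_2\leq C\sqrt\delta$.

Put $e=dk$. The Nash inequality on $\Z^e$ reads
$\|h\|^{2+4/e}\leq C\|\nabla h\|^2\|h\|_{\ell^1}^{4/e}$. Together
with~\eqref{e:grad} it yields
$\|G_t\|_2^2\leq\|h_t\|^2\leq C\delta^{e/(e+2)}$. Since $a$ is non-increasing
and $\delta\leq C$,
\[
a(t+1)\leq\int_t^{t+1}\bigl(\|G_s\|_2^2+\|O_s\|_2^2\bigr)ds
\leq C\delta^{e/(e+2)} .
\]
So $a(t)-a(t+1)\geq c\,a(t+1)^{1+2/e}$. Distinguishing whether or not
$a(t+1)\leq a(t)/2$, we see that $a^{-2/e}$ increases by at least a constant
in each unit of time. This is the first bound.

For the second one, $\|T_k(t)A\|_\op$ is the supremum of
$|\langle T_k^*(t)(vv^*),A\rangle|$ over the unit vectors $v=\Pi v$. We apply
the first bound to $T_k^*$.
\end{proof}

Composing the two bounds and using~\eqref{e:sup}, we find
\begin{equation}\label{e:linsup}
\E\|n_t\|_\infty^{k+1}\leq C(1+t)^{d-kd/2}\qquad\text{if }F=0 .
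\end{equation}

\section{The hierarchy of moments}\label{s:hierarchy}

We return to the non-linear equation. We need its moments in a slightly
general form, with a stopping time and with one distinguished factor.

\begin{definition}\label{d:moments}
Let $\tau$ be a stopping time with values in $\{1,2,\dots,\infty\}$, let
$\varphi$ be a deterministic unit vector, and let $\varphi_t=S(t,0)\varphi$.
The moments associated with $(\tau,\varphi)$ are
\[
\Gamma^k_t=\E\bigl[\one_{\tau>t}\,\varphi_t\varphi_t^*\otimes
(\psi_t\psi_t^*)^{\otimes(k-1)}\bigr],\qquad k\geq1 .
\]
We put $a_k(t)=\|\Gamma_t^k\|_2^2$ and $D_k(t)=\|(\Gamma_t^k)^\perp\|_2^2$.
\end{definition}

These operators are positive and have trace at most one. They are bosonic if
$\varphi=\psi_0$.

\begin{proposition}\label{p:hierarchy}
Between consecutive integer times,
$\partial_t\Gamma^k=L_k\Gamma^k+N^k$, where $N^k=(N^k)^\perp$. For every
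function $w$ of the variable $x_1$, acting by multiplication on the left,
\begin{equation}\label{e:N}
\|wN^k_t\|_2^2\leq C\sum_{j=1}^p\|w(\Gamma_t^{k+j})^\perp\|_2^2 .
\end{equation}
Consequently, for all $0\leq s\leq t$,
\begin{gather}
a_k(t)+\gamma\int_s^tD_k\leq a_k(s)+C\sum_{j=1}^p\int_s^tD_{k+j},
\label{e:energy}\\
0\leq\Gamma^k_t\leq T_k(t-s)\Gamma_s^k+R,\qquad\text{where}\quad
\|R\|_2^2\leq C\sum_{j=1}^p\int_s^tD_{k+j}.\label{e:duhamel}
\end{gather}
\end{proposition}

\begin{proof}
For $t$ in $[l,l+1)$ with $l$ an integer, $\one_{\tau>t}=\one_{\tau>l}$ is
$\mathcal F_l$-measurable. Let $\rho_t$ be the rank-one operator in
Definition~\ref{d:moments}. It\^o's formula for $\rho_t(x,y)$ gives the
equation, with
\[
N_t^k(x,y)=-i\sum_z\bigl(\kappa_z(x)-\kappa_z(y)\bigr)
\E\bigl[\one_{\tau>t}V_t(z)\rho_t(x,y)\bigr].
\]
All the terms are continuous in the Hilbert--Schmidt norm on $[l,l+1)$, so
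the equation holds in that norm. Clearly $N^k(x,y)=0$ if $x\sim y$.

Let $xz^j$ be the configuration $x$ followed by $j$ copies of $z$. Then
\[
\E\bigl[\one_{\tau>t}V_t(z)\rho_t(x,y)\bigr]
=\sum_{j=1}^pg_j\,\Gamma_t^{k+j}(xz^j,yz^j).
\]
If $x\not\sim y$, then $xz^j\not\sim yz^j$. For each pair $(x,y)$ at most
$2k$ sites $z$ contribute, and the map $(x,y,z)\mapsto(xz^j,yz^j)$ is
injective. Squaring and summing gives~\eqref{e:N}.

By~\eqref{e:diss}, between integer times
\[
a_k'\leq-2\gamma D_k+2D_k^{1/2}\|N^k\|_2
\leq-\gamma D_k+\gamma^{-1}\|N^k\|_2^2 .
\]
At an integer time $\Gamma^k$ decreases by a positive operator and remains
positive, so $a_k$ does not increase. This proves~\eqref{e:energy}. In
Duhamel's formula these jumps contribute negative operators, because $T_k$
preserves positivity. So~\eqref{e:duhamel} holds with
$R=\int_s^tT_k(t-u)N_u^k\,du$, by Lemma~\ref{l:kato}.
\end{proof}

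Recall that $0\leq A\leq B$ implies $\|A\|_2\leq\|B\|_2$ and
$\|A\|_\op\leq\|B\|_\op$. We can now show that weak decay improves itself.

\begin{proposition}\label{p:improve}
Let $\varphi=\psi_0$. Suppose that there are constants $c_k$ such that
\begin{equation}\label{e:weak}
\E\bigl[\one_{\tau>t}\|n_t\|_\infty^k\bigr]\leq c_k(1+t)^{-k/8},
\qquad k\geq1,\ t\geq0 .
\end{equation}
Then, for all $k\geq1$ and with constants that also depend on $(c_j)_j$,
\begin{gather}
a_k(t)+\int_t^\infty D_k\leq C(1+t)^{-kd/2},\label{e:sharp}\\
\E\bigl[\one_{\tau>t}\|n_t\|_\infty^{k+1}\bigr]\leq C(1+t)^{d-kd/4}.
\label{e:better}
\end{gather}
\end{proposition}

\begin{proof}
Let $(\psi',\tau',W')$ be an independent copy of $(\psi,\tau,W)$, and let
$q_t=\sum_x\overline{\psi_t'(x)}\psi_t(x)$. Then
$a_k(t)=\E[\one_{\tau\wedge\tau'>t}|q_t|^{2k}]$. In the equation for $q$ the
operator $H$ cancels:
\[
dq=-\gamma q\,dt-i\sum_x(V-V')\overline{\psi'}\psi\,dt
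-i\sigma\sum_x\overline{\psi'}\psi\,(dW-dW').
\]
The second drift term is bounded by $C(\|n\|_\infty+\|n'\|_\infty)$. The
quadratic variation of the martingale grows at the rate
$2\gamma\sum_xnn'\leq2\gamma\|n\|_\infty$. We solve the equation by variation
of constants. On the event $\{\tau\wedge\tau'>t\}$ we may insert
$\one_{\tau\wedge\tau'>u}$ in the integrands. The inequalities of Minkowski
and Burkholder--Davis--Gundy, together with~\eqref{e:weak}, give
\[
a_k(t)^{1/(2k)}\leq e^{-\gamma t}
+C\int_0^t\frac{e^{-\gamma(t-u)}}{(1+u)^{1/8}}\,du
+C\Bigl(\int_0^t\frac{e^{-2\gamma(t-u)}}{(1+u)^{1/8}}\,du\Bigr)^{1/2}.
\]
Hence $D_k(t)\leq a_k(t)\leq C(1+t)^{-k/8}$.

Fix $\nu>0$. We prove by downward induction on $k$ that
\[
a_k(t)+\int_t^\infty D_k\leq C(1+t)^{-\min(kd/2,\,\nu)} .
\]
We have just seen this for $k\geq8(\nu+1)$. Suppose it holds at all levels
above $k$. By~\eqref{e:duhamel} with $s=t/2$ and Proposition~\ref{p:nash},
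\[
a_k(t)\leq C(1+t)^{-kd/2}+C\sum_{j=1}^p\int_{t/2}^\infty D_{k+j}.
\]
This bounds $a_k$, and then~\eqref{e:energy} bounds the integral of $D_k$.
Since $\nu$ is arbitrary, \eqref{e:sharp} follows. Finally~\eqref{e:better}
follows from~\eqref{e:sup} and $\|\Gamma^k\|_\op\leq a_k^{1/2}$.
\end{proof}

\section{Girsanov transformation and decay}\label{s:girsanov}

In this section we prove~\eqref{e:weak} with $\tau=\infty$. The decay
in~\eqref{e:better} is faster than the one assumed in~\eqref{e:weak}. A
solution of small amplitude therefore has a good chance of staying below the
threshold forever.

\begin{lemma}\label{l:stay}
Let $\tau_*=\min\{j\geq1:\|n_j\|_\infty>(1+j)^{-1/8}\}$, where $j$ is an
integer and $\min\emptyset=\infty$. Then $\PP(\tau_*=j)\leq Cj^{-\nu}$ for
every $\nu$. Moreover there is $\eta>0$ such that
$\PP(\tau_*=\infty)\geq1/2$ whenever $\|n_0\|_\infty\leq\eta$.
\end{lemma}

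\begin{proof}
By Lemma~\ref{l:pathwise}\,\emph{i}, on $\{\tau_*>t\}$ we have
$\|n_t\|_\infty\leq2e^{4d}(1+t)^{-1/8}$. So Proposition~\ref{p:improve}
applies to $\tau_*$, with constants independent of $\psi_0$. On
$\{\tau_*=j\}$ we have $\tau_*>j-1$ and
$\|n_{j-1}\|_\infty>e^{-4d}(1+j)^{-1/8}$. By~\eqref{e:better} and Markov's
inequality,
\[
\PP(\tau_*=j)\leq Cj^{(k+1)/8+d-kd/4},
\]
and the exponent tends to $-\infty$ with $k$.

Choose $j_0$ such that $\PP(j_0<\tau_*<\infty)\leq1/2$ for all $\psi_0$, and
put $\eta=e^{-4dj_0}(1+j_0)^{-1/8}$. If $\|n_0\|_\infty\leq\eta$, then
$\tau_*>j_0$ by Lemma~\ref{l:pathwise}\,\emph{i}.
\end{proof}

To reach a small amplitude we change the measure. Let
\[
\mathcal E_t=\int_0^t\|V_s\|^2ds,\qquad
Z_t=\exp\Bigl\{-\frac1\sigma\sum_x\int_0^tV_s(x)\,dW_s(x)
-\frac{\mathcal E_t}{2\gamma}\Bigr\}.
\]
We have $\|V_s\|^2\leq C\|n_s\|_\infty\leq C$. Hence $Z$ is a martingale and
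$\E Z_t^2\leq e^{Ct}$. By Girsanov's theorem, under $\mathbb Q_t=Z_t\PP$ the
processes $W(x)+\sigma^{-1}\int_0^\cdot V_s(x)ds$ are independent Brownian
motions on $[0,t]$, and $\psi$ solves the linear equation driven by them.

\begin{lemma}\label{l:reach}
For every $\eta>0$ there are an integer $t_0\geq1$ and $c_0>0$ such that
$\PP(\|n_{t_0}\|_\infty\leq\eta)\geq c_0$ for all $\psi_0$.
\end{lemma}

\begin{proof}
Call the event $E$. By~\eqref{e:linsup} with $k=3$ we can choose $t_0$ such
that $\mathbb Q_{t_0}(E)\geq1/2$ for all $\psi_0$. By the Cauchy--Schwarz
inequality, $1/4\leq\PP(E)\,\E Z_{t_0}^2\leq\PP(E)e^{Ct_0}$.
\end{proof}

\begin{proposition}\label{p:weak}
For all $k\geq1$ we have $\E\|n_t\|_\infty^k\leq C(1+t)^{-k/8}$. In
particular, if $\varphi=\psi_0$, then \eqref{e:sharp} and~\eqref{e:better}
hold for every $\tau$, with constants independent of $\tau$.
\end{proposition}

\begin{proof}
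Take $\eta$, $t_0$ and $c_0$ from the two lemmas. We make a sequence of
attempts, the first of which starts at time $0$. An attempt starting at time
$s$ fails at time $s+t_0$ if $\|n_{s+t_0}\|_\infty>\eta$. Otherwise, let
$\tau_*$ be the time of Lemma~\ref{l:stay} for the solution restarted at
$s+t_0$. The attempt succeeds if $\tau_*=\infty$, and fails at time
$s+t_0+\tau_*$ if not. A new attempt starts as soon as the previous one
fails.

The starting times are integer-valued stopping times. By the Markov property,
each attempt succeeds with conditional probability at least $c_0/2$. Let
$\xi_l$ be the duration of the $l$-th attempt if it takes place and fails,
and zero otherwise. By Lemma~\ref{l:stay},
$\E\xi_l^\nu\leq C(1-c_0/2)^{l-1}$ for every $\nu\geq1$. Hence all the
moments of $\Theta=t_0+\sum_l\xi_l$ are bounded uniformly in $\psi_0$.

Almost surely some attempt succeeds, and then
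$\|n_t\|_\infty\leq C(1+t-\Theta)^{-1/8}$ for all $t\geq\Theta$. Therefore
\[
\E\|n_t\|_\infty^k\leq\PP(\Theta>t/2)+C(1+t)^{-k/8}\leq C(1+t)^{-k/8}.
\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:decay}
Let $U$ be any bounded potential. For all $k\geq1$ and $t\geq0$,
\begin{equation}\label{e:op}
\bigl\|\E(\psi_t\psi_t^*)^{\otimes k}\bigr\|_\op\leq C(1+t)^{-(k+1)d/4}.
\end{equation}
In particular $\sup_x\E|\psi_t(x)|^2\leq C(1+t)^{-d/2}$. Moreover, for every
$\delta>0$, almost surely $\|\psi_t\|_\infty=O(t^{-d/8+\delta})$ as
$t\to\infty$.
\end{theorem}

\begin{proof}
Take $\tau=\infty$ and $\varphi=\psi_0$. By~\eqref{e:duhamel} with $s=t/2$,
the second bound of Proposition~\ref{p:nash} and~\eqref{e:sharp},
\[
\|\Gamma_t^k\|_\op\leq C(1+t)^{-kd/4}a_k(t/2)^{1/2}+\|R\|_2
\leq C(1+t)^{-kd/2}+C(1+t)^{-(k+1)d/4}.
\]
This proves~\eqref{e:op}. By~\eqref{e:better},
$\PP(\|n_j\|_\infty>j^{-d/4+2\delta})\leq Cj^{5d/4-2\delta(k+1)}$, which is
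summable over the integers $j$ when $k$ is large. We conclude by the
Borel--Cantelli lemma and Lemma~\ref{l:pathwise}\,\emph{i}.
\end{proof}

\section{Diffusive bounds}\label{s:transport}

We now show that the propagator $S(t,0)$ moves mass over distances of order
at most $\sqrt t$. Working with the propagator, rather than with $\psi$,
allows us to decompose the initial datum linearly.

\begin{proposition}\label{p:moments}
Fix $t\geq0$ and let $\ell=\sqrt{1+t}$. Let $\varphi$ be a unit vector
supported in a lattice cube $B$ of side $\lceil\ell\rceil$, and let
$r=1+\dist(\cdot,B)$. Then for every $\nu\geq0$,
\[
\E\sum_xr(x)^\nu|(S(t,0)\varphi)(x)|^2\leq C\ell^\nu ,
\]
with $C$ independent of $t$, $B$ and $\varphi$.
\end{proposition}

\begin{proof}
Consider the moments associated with $(\infty,\varphi)$. In the first two
steps $B$ is fixed, and $u\geq0$ is an arbitrary time.

\emph{Step 1: unweighted bounds.} We use an independent copy as in
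Proposition~\ref{p:improve}. Proposition~\ref{p:weak} gives
$\E|q_u|^{2k}\leq C(1+u)^{-kd/2}$, so
\[
a_k(u)=\E\bigl[|\langle\varphi_u',\varphi_u\rangle|^2|q_u|^{2(k-1)}\bigr]
\leq C(1+u)^{-(k-1)d/2}.
\]
Downward induction in~\eqref{e:energy}, starting from $D_k\leq a_k$ for large
$k$, gives $\int_u^\infty D_k\leq C(1+u)^{-d/2}$ for all $k\geq2$. For $k=1$
every operator is bosonic, so~\eqref{e:duhamel} and Proposition~\ref{p:nash}
bound $a_1$ as well. Thus
\begin{equation}\label{e:tagged}
a_k(u)\leq C(1+u)^{-d/2}\qquad\text{for all }k\geq1 .
\end{equation}

\emph{Step 2: weighted bounds.} Fix an integer $m>\nu+d/2$, regard $r$ as a
function of $x_1$, and put
\[
I_k=\|r^m\Gamma^k\|_2^2,\qquad J_k=\|r^m(\Gamma^k)^\perp\|_2^2 .
\]
These are finite and continuous in time, by
Lemma~\ref{l:pathwise}\,\emph{iii} with an exponent larger than $m$. We claim
that
\begin{equation}\label{e:weighted}
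\sup_{[0,u]}I_k+\int_0^uJ_k\leq C(1+u)^{m-d/2}.
\end{equation}
For large $k$ this follows from
\[
J_k(u)\leq I_k(u)
\leq\E\bigl[\|r^m\varphi_u\|\,\|r^m\varphi_u'\|\,|q_u|^{2(k-1)}\bigr]
\leq C(1+u)^{2m-(k-1)d/2}.
\]

For the induction step, observe that $A=r^m\Gamma^k$ solves
\[
A'=L_kA+MA+r^mN^k,\qquad M=-i(r^mH_kr^{-m}-H_k).
\]
The entry $M(x,x')$ vanishes unless $x'$ is obtained from $x$ by moving $x_1$
to a neighbouring site. In that case $x'\not\sim x$, and the entry is bounded
both by $C/r(x_1)$ and by $C/r(x_1')$. Hence
$\langle A^\circ,MA^\circ\rangle=0$, and
\[
|\langle A,MA\rangle|
\leq\|A^\perp\|_2\bigl(\|MA\|_2+\|M^*A^\circ\|_2\bigr)
\leq CJ_k^{1/2}\|r^{m-1}\Gamma^k\|_2 .
\]
By H\"older's inequality,
$\|r^{m-1}\Gamma^k\|_2^2\leq I_k^{1-1/m}a_k^{1/m}$. Using also
\eqref{e:diss}, \eqref{e:N} and~\eqref{e:tagged}, we obtain
\[
I_k'+\gamma J_k\leq CI_k^{1-1/m}(1+u)^{-d/(2m)}+C\sum_{j=1}^pJ_{k+j}.
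\]
Suppose that~\eqref{e:weighted} holds at all levels above $k$, and let $y$ be
its left-hand side at level $k$. Since $I_k(0)=1$,
\[
y\leq Cy^{1-1/m}(1+u)^{1-d/(2m)}+C(1+u)^{m-d/2}.
\]
Young's inequality now gives~\eqref{e:weighted}.

\emph{Step 3: conclusion.} Keeping only the diagonal entries in $I_1(t)$, we
have
\[
\sum_xr(x)^{2m}\bigl(\E|\varphi_t(x)|^2\bigr)^2\leq C\ell^{2m-d}.
\]
The sites with $r\leq\ell$ contribute at most $\ell^\nu$ to the sum in the
statement. For $R\geq\ell$ there are at most $CR^d$ sites with $r\leq R$. By
the Cauchy--Schwarz inequality, the remaining sites therefore contribute at
most
\[
C\ell^{m-d/2}\Bigl(\sum_{r(x)>\ell}r(x)^{2\nu-2m}\Bigr)^{1/2}\leq C\ell^\nu .
\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:transport}
Let $U$ be any bounded potential. Let $f$ be a bounded real function on
$\Z^d$, let $s\leq t$, and let $\chi$ be an $\mathcal F_s$-measurable unit
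vector. Then for every $\nu\geq1$,
\begin{equation}\label{e:comm}
\E\bigl\|[f,S(t,s)]\chi\bigr\|^{2\nu}\leq C\,\Lip(f)^{2\nu}(1+t-s)^\nu ,
\end{equation}
with $C$ independent of $f$ and $\chi$. If $|x|\psi_0\in\ell^2$, then
$ct\leq\E\sum_x|x|^2n_t(x)\leq Ct$ for all large $t$.
\end{theorem}

\begin{proof}
By the Markov property we may take $s=0$ and $\chi$ deterministic. Write
$S=S(t,0)$ and $\ell=\sqrt{1+t}$. Partition $\Z^d$ into cubes $B$ of side
$\lceil\ell\rceil$. Put $\chi_B=\one_B\chi$ and
$\omega_B=1+\dist(\cdot,B)/\ell$, and let $f_B$ be the value of $f$ at some
point of $B$. Then $|f-f_B|\leq C\ell\Lip(f)\,\omega_B$, and
\[
[f,S]\chi=\sum_B(f-f_B)S\chi_B-S\sum_B(f-f_B)\chi_B .
\]
The last term has norm at most $C\ell\Lip(f)$. Since
$\sum_B\omega_B(x)^{-d-1}\leq C$, the squared norm of the first term is at
most
\[
C\ell^2\Lip(f)^2\sum_B\sum_x\omega_B(x)^{d+3}|(S\chi_B)(x)|^2 .
\]
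As $S$ is unitary, the numbers $|(S\chi_B)(x)|^2$ form a probability
distribution on the pairs $(B,x)$. By Jensen's inequality and
Proposition~\ref{p:moments}, the $\nu$-th moment of the double sum is at most
\[
\sum_B\E\sum_x\omega_B(x)^{\nu(d+3)}|(S\chi_B)(x)|^2
\leq C\sum_B\|\chi_B\|^2=C .
\]
This proves~\eqref{e:comm}.

Taking $f=|x|\wedge R$ and letting $R\to\infty$, we get for every
deterministic $\chi\in\ell^2$
\begin{equation}\label{e:msd}
\E\bigl\||x|S\chi\bigr\|^2\leq2\bigl\||x|\chi\bigr\|^2+C(1+t)\|\chi\|^2 .
\end{equation}
This gives the upper bound on the mean square displacement. For the lower
bound, Theorem~\ref{thm:decay} shows that for small $c$ and large $t$ the
ball of radius $c\sqrt t$ contains at most half of the mean mass.
\end{proof}

Write $\langle f\rangle_t=\sum_xf(x)n_t(x)$. The identity
$S^*fS-f=S^*[f,S]$ has two consequences that we shall use. The first is
\begin{equation}\label{e:increment}
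\E\bigl|\langle f\rangle_t-\langle f\rangle_s\bigr|^{2\nu}
\leq C\,\Lip(f)^{2\nu}(1+t-s)^\nu .
\end{equation}
The second, obtained from the case $F=0$, is
\begin{equation}\label{e:linincrement}
\|T_1^*(t)f-f\|_\op\leq C\,\Lip(f)\sqrt{1+t}.
\end{equation}

\section{The diffusion matrix}\label{s:homog}

In this section and the next, $U$ is a realization of a uniformly bounded
random field, stationary and ergodic under the shifts $\theta_z$ of $\Z^d$
and independent of the noise. Its expectation is denoted by $\mathbf E$. The
present section concerns only the linear equation.

For $\beta>0$ define the symmetric stochastic matrix
\[
K_\beta(x,y)=\beta\int_0^\infty e^{-\beta s}|e^{isH}(x,y)|^2\,ds .
\]
Conjugating $H$ by an exponential weight gives
$|e^{isH}(x,y)|\leq e^{C\alpha s-\alpha|x-y|}$ for $0<\alpha\leq1$. For
nearest neighbours, the power series gives $|e^{isH}(x,y)|\geq s/2$ when $s$
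is small. Choosing $\alpha$ small, we find for $0\leq\lambda\leq1$
\begin{equation}\label{e:K}
\begin{gathered}
K_{\gamma+\lambda}(x,y)\leq Ce^{-c|x-y|},\qquad
|K_{\gamma+\lambda}-K_\gamma|(x,y)\leq C\lambda e^{-c|x-y|},\\
K_\gamma(x,y)\geq c\quad\text{if }|x-y|=1 .
\end{gathered}
\end{equation}

\begin{definition}
The diffusion matrix $\Sigma$ is the symmetric matrix given by
\begin{equation}\label{e:Sigma}
\xi\cdot\Sigma\xi=\inf_\zeta\mathbf E\sum_z\gamma K_\gamma(0,z)
\bigl(\xi\cdot z+\zeta(\theta_zU)-\zeta(U)\bigr)^2,\qquad\xi\in\R^d,
\end{equation}
where $\zeta$ ranges over the bounded measurable functions of the potential.
We put $\mathcal G=\frac12\nabla\cdot\Sigma\nabla$, an operator on $\R^d$.
\end{definition}

Keeping only the terms $|z|=1$ and using Jensen's inequality, we see that
$\Sigma$ is positive definite. For a function $h$ on $\R^d$, let
$h^\eps(x)=h(\eps x)$, $x\in\Z^d$.

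We use the following case of the homogenization theorem of
Faggionato~\cite[Section~4]{Fa}. It applies to stationary, ergodic,
symmetric and irreducible jump rates $c(x,y)$ on $\Z^d$ with
$\mathbf E\sum_zc(0,z)(1+|z|^2)<\infty$, and so by~\eqref{e:K} to
$c=\gamma K_\gamma$. (The aperiodicity assumption of~\cite{Fa} is met by
adding independent marks to the environment, as explained there. Averaging
$\zeta$ over the marks shows that this does not change~\eqref{e:Sigma}.)

\begin{proposition}[\cite{Fa}]\label{p:fagg}
For almost every $U$ and every $h\in C_c(\R^d)$, the solution
$v_\eps\in\ell^2$ of $\eps^2v_\eps+\gamma(1-K_\gamma)v_\eps=\eps^2h^\eps$
satisfies
\[
\lim_{\eps\to0}\eps^{d/2}
\bigl\|v_\eps-\bigl((1-\mathcal G)^{-1}h\bigr)^\eps\bigr\|=0 .
\]
\end{proposition}

We call such a potential \emph{typical}. This property involves neither $F$
nor $\psi_0$.

\begin{proposition}\label{p:homog}
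Let $U$ be typical and $g\in C_c^\infty(\R^d)$ be real. If $\eps\to0$ and
$\eps^2t\to1$, then
\[
\bigl\|T_1^*(t)g^\eps-(e^{\mathcal G}g)^\eps\bigr\|_\op\to0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: resolvents.} Let $f\in\ell^2$ be real, $0<\lambda\leq1$ and
$\beta=\gamma+\lambda$. We compare the operator
$A=\lambda(\lambda-L_1^*)^{-1}f$ with the function
$v=\lambda(\lambda+\gamma(1-K_\gamma))^{-1}f$. Testing each resolvent
equation with its solution, and using \eqref{e:diss} and~\eqref{e:K}, we get
\[
\|A^\perp\|_2^2+\|\nabla v\|^2\leq C\lambda\|f\|^2 .
\]
Let $a$ be the diagonal of $A$. Then $\beta A-i[H,A]=\lambda f+\gamma a$,
that is
\[
A=\int_0^\infty e^{-\beta s}e^{isH}(\lambda f+\gamma a)e^{-isH}\,ds .
\]
Taking the diagonal gives $\beta a=K_\beta(\lambda f+\gamma a)$. Therefore
\[
\bigl(\lambda+\gamma(1-K_\beta)\bigr)(a-v)
=\lambda(K_\beta-1)f+\gamma(K_\beta-K_\gamma)v .
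\]
The two matrices on the right annihilate constants, so by~\eqref{e:K} the
right-hand side has norm at most $C\lambda(\|\nabla f\|+\|\nabla v\|)$. The
operator on the left is bounded below by $\lambda$. We conclude that
\[
\|A-v\|_2\leq C\bigl(\|\nabla f\|+\sqrt\lambda\|f\|\bigr).
\]
Now take $\lambda=\eps^2$ and $f=h^\eps$, and put
\[
R_\eps=\eps^2(\eps^2-L_1^*)^{-1},\qquad
e_\eps(h)=R_\eps h^\eps-\bigl((1-\mathcal G)^{-1}h\bigr)^\eps .
\]
By Proposition~\ref{p:fagg}, $\eps^{d/2}\|e_\eps(h)\|_2\to0$ for
$h\in C_c^\infty$. Since $R_\eps$ is a contraction, this quantity is bounded
by a Schwartz seminorm of $h$, uniformly in $\eps\leq1$. So it tends to zero
for all Schwartz functions.

\emph{Step 2: semigroups.} This is the Trotter--Kato argument. Let
$h_s=e^{s\mathcal G}(1-\mathcal G)g$ and $u>0$. Differentiating
$T_1^*((u-s)/\eps^2)R_\eps h_s^\eps$ in $s$, we find
\[
T_1^*(u/\eps^2)R_\eps h_0^\eps-R_\eps h_u^\eps
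=\int_0^uT_1^*\bigl((u-s)/\eps^2\bigr)\,
e_\eps\bigl((1-\mathcal G)h_s\bigr)\,ds .
\]
Also $R_\eps h_s^\eps=(e^{s\mathcal G}g)^\eps+e_\eps(h_s)$. By Step 1 and
dominated convergence,
\begin{equation}\label{e:HSconv}
\eps^{d/2}\bigl\|T_1^*(u/\eps^2)g^\eps-(e^{u\mathcal G}g)^\eps\bigr\|_2\to0 .
\end{equation}

\emph{Step 3: operator norm.} Fix $\delta\in(0,1)$. Put
$\bar g=e^{(1-\delta)\mathcal G}g$ and $t'=t-(1-\delta)\eps^{-2}$, so that
$\eps^2t'\to\delta$. The difference to be estimated equals
\[
T_1^*(t')\bigl[T_1^*(t-t')g^\eps-\bar g^\eps\bigr]
+\bigl[T_1^*(t')\bar g^\eps-\bar g^\eps\bigr]
+(\bar g-e^{\mathcal G}g)^\eps .
\]
The first term tends to zero in operator norm, by~\eqref{e:HSconv} and the
second bound of Proposition~\ref{p:nash}. By~\eqref{e:linincrement}, the
upper limit of the norm of the second term is at most $C\sqrt\delta$. The
third term has norm at most $C\delta$. We let $\delta\to0$.
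\end{proof}

\section{Normal diffusion}\label{s:clt}

It remains to compare a single realization of the non-linear evolution with
the averaged linear one. The next estimate holds for any bounded potential.

\begin{proposition}\label{p:variance}
Let $f$ be a real function of finite support, let $s\geq1$ be an integer and
let $t\geq s$. Then
$Y=\langle f\rangle_t-\langle\psi_s,(T_1^*(t-s)f)\psi_s\rangle$ satisfies
\[
\E Y^2\leq C\bigl(\|f\|^2s^{-3d/4}+\|f\|_\infty\|f\|\,s^{-d/2}\bigr),
\]
with $C$ independent of $f$.
\end{proposition}

\begin{proof}
For $u\in[s,t]$ let $A_u=T_1^*(t-u)f$ and
$X_u=\langle\psi_u,A_u\psi_u\rangle$. Then $Y=X_t-X_s$. By
Section~\ref{s:linear},
\[
|X_u|\leq\|f\|_\infty,\qquad\|A_u\|_2\leq\|f\|,\qquad
\int_s^t\|A_u^\perp\|_2^2\,du\leq C\|f\|^2 .
\]
It\^o's formula gives
\[
dX_u=\langle\psi_u,i[V_u,A_u]\psi_u\rangle\,du
+\sigma\sum_x\langle\psi_u,i[\one_{\{x\}},A_u]\psi_u\rangle\,dW_u(x).
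\]
We estimate the two terms of $\E Y^2=\E[X_t^2-X_s^2]-2\E[X_sY]$ separately.
Throughout, $\varphi=\psi_0$.

For $E\in\mathcal F_s$, let $\tau=\infty$ on $E$ and $\tau=s$ elsewhere. For
the associated moments, $\E[\one_EY]=\int_s^t\tr(A_uN_u^1)\,du$. Only
$A_u^\perp$ contributes to the trace. By \eqref{e:N} and~\eqref{e:sharp},
$\int_s^\infty\|N^1\|_2^2\leq Cs^{-d}$. Hence
$|\E[\one_EY]|\leq C\|f\|s^{-d/2}$. We apply this to the event where
$\E[Y|\mathcal F_s]>0$ and to its complement, and obtain
\[
|\E[X_sY]|\leq\|f\|_\infty\,\E\bigl|\E[Y|\mathcal F_s]\bigr|
\leq C\|f\|_\infty\|f\|s^{-d/2}.
\]

For the other term take $\tau=\infty$. Since
$X_u^2=\langle\psi_u^{\otimes2},(A_u\otimes A_u)\psi_u^{\otimes2}\rangle$,
\[
\E[X_t^2-X_s^2]=\int_s^t\tr\bigl((A_u\otimes A_u)N_u^2\bigr)du
+\gamma\int_s^t\sum_x\E\bigl|\langle\psi_u,[\one_{\{x\}},A_u]\psi_u\rangle\bigr|^2du .
\]
We have $\|(A\otimes A)^\perp\|_2^2\leq2\|A\|_2^2\|A^\perp\|_2^2$ and
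$\int_s^\infty\|N^2\|_2^2\leq Cs^{-3d/2}$. So the first integral is at most
$C\|f\|^2s^{-3d/4}$ in absolute value. In the second one we may replace $A$
by $A^\perp$. With $v_x=\delta_x\otimes A_u^\perp\delta_x$, the integrand is
at most
\[
4\sum_x\E\bigl[|\psi_u(x)|^2|(A_u^\perp\psi_u)(x)|^2\bigr]
=4\sum_x\langle v_x,\Gamma_u^2v_x\rangle
\leq4\|\Gamma_u^2\|_\op\|A_u^\perp\|_2^2 .
\]
By~\eqref{e:op} with $k=2$, its integral is also at most
$C\|f\|^2s^{-3d/4}$.
\end{proof}

\begin{theorem}\label{thm:clt}
Let $d\geq1$ and $\sigma>0$. Let $U$ be a uniformly bounded, stationary and
ergodic potential, and let $\Sigma$ be the positive definite
matrix~\eqref{e:Sigma}. For almost every $U$, the following holds for every
real polynomial $F$ and every $\psi_0\in\ell^2(\Z^d)$ of norm one.
\begin{enumerate}[\hspace{1em}\it i.]
\item Almost surely, for all bounded continuous $g:\R^d\to\R$,
\[
\lim_{t\to\infty}\sum_xg\Bigl(\frac x{\sqrt t}\Bigr)|\psi_t(x)|^2
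=\int g\,d\mathcal N(0,\Sigma).
\]
\item If $|x|\psi_0\in\ell^2$, then
\[
\lim_{t\to\infty}\E\,\Bigl|\frac1t\sum_x|x|^2|\psi_t(x)|^2-\tr\Sigma\Bigr|=0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
A constant term in $F$ only changes the global phase, so we may assume
$F(0)=0$ as before. Let $U$ be typical. Both sides in \emph{i} are integrals
against probability measures. It is therefore enough to prove the almost sure
convergence for each $g$ in a countable subset of $C_c^\infty(\R^d)$ that is
dense in $C_0(\R^d)$. Fix such a $g$ and put
\[
t_j=j^{32},\qquad s_j=j^{24}=t_j^{3/4},\qquad
f_j=g(\cdot/\sqrt{t_j}),\qquad\bar f_j=(e^{\mathcal G}g)(\cdot/\sqrt{t_j}).
\]
We have $\|f_j\|^2\leq Ct_j^{d/2}$. By Proposition~\ref{p:variance},
\[
\E\bigl|\langle f_j\rangle_{t_j}
-\langle\psi_{s_j},(T_1^*(t_j-s_j)f_j)\psi_{s_j}\rangle\bigr|^2
\leq C\bigl(t_j^{-d/16}+t_j^{-d/8}\bigr)\leq Cj^{-2}.
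\]
By Proposition~\ref{p:homog}, $\|T_1^*(t_j-s_j)f_j-\bar f_j\|_\op\to0$.
By~\eqref{e:increment},
\[
\E\bigl|\langle\bar f_j\rangle_{s_j}-\langle\bar f_j\rangle_0\bigr|^2
\leq Cs_j/t_j=Cj^{-8}.
\]
Finally $\langle\bar f_j\rangle_0\to(e^{\mathcal G}g)(0)$ by dominated
convergence. The two second moments above are summable in $j$, so almost
surely
\[
\langle f_j\rangle_{t_j}\to(e^{\mathcal G}g)(0)=\int g\,d\mathcal N(0,\Sigma).
\]

We pass to arbitrary times. Since $t_{j+1}-t_j\leq Cj^{31}$,
estimate~\eqref{e:increment} with $\nu=33$ gives
\[
\sum_j\ \sum_{t\in[t_j,t_{j+1}]\cap\Z}
\E\bigl|\langle f_j\rangle_t-\langle f_j\rangle_{t_j}\bigr|^{66}
\leq C\sum_jj^{31-33}<\infty .
\]
By~\eqref{e:flux}, $\langle f_j\rangle_t$ varies by at most $Ct_j^{-1/2}$
between consecutive integers. Also
$\|g(\cdot/\sqrt t)-f_j\|_\infty\to0$ uniformly for $t\in[t_j,t_{j+1}]$,
because $t_{j+1}/t_j\to1$. This proves \emph{i}.

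For \emph{ii}, apply \emph{i} and bounded convergence to
$g(z)=|z|^2\wedge R^2$. It remains to control the sites with
$|x|>R\sqrt t$. Let $B$ be a cube of side $\lceil\sqrt{1+t}\rceil$ centred as
nearly as possible at the origin. Write $\psi_0=\chi+\chi'$ with
$\chi=\one_B\psi_0$, so that $\|\chi'\|\to0$ as $t\to\infty$.
Proposition~\ref{p:moments} gives $\E\||x|^2S(t,0)\chi\|^2\leq Ct^2$ for
$t\geq1$. Using~\eqref{e:msd} for $\chi'$, we obtain
\[
\frac1t\,\E\sum_{|x|>R\sqrt t}|x|^2n_t(x)
\leq\frac C{R^2}+\frac Ct\bigl\||x|\psi_0\bigr\|^2+C\|\chi'\|^2 .
\]
We let $t\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Applications}\label{s:appl}

Theorem~\ref{thm:clt} covers the non-linear Anderson model, in which the
$U(x)$ are bounded, independent and identically distributed. It also covers
the non-linear Aubry--Andr\'e model,
$U(x)=\lambda\cos2\pi(\alpha x+\vartheta)$ with $\alpha$ irrational, for
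almost every phase $\vartheta$. The strength of the disorder is arbitrary in
both cases. Without a static potential the constant is explicit.

\begin{corollary}
Let $U=0$, and let $F$ and $\psi_0\in\ell^2\setminus\{0\}$ be arbitrary.
Almost surely, the distribution of $x/\sqrt t$ under
$|\psi_t(x)|^2/\|\psi_0\|^2$ converges weakly to
$\mathcal N(0,4\sigma^{-2}\mathrm{Id})$. If $|x|\psi_0\in\ell^2$, then
\[
\E\sum_x|x|^2|\psi_t(x)|^2\sim\frac{4d}{\sigma^2}\,\|\psi_0\|^2\,t .
\]
In particular this applies when $\psi_0$ is a breather of the equation
without noise.
\end{corollary}

\begin{proof}
The rates are deterministic, so by Jensen's inequality the infimum
in~\eqref{e:Sigma} is attained at $\zeta=0$. The Fourier transform gives
$\sum_z(\xi\cdot z)^2|e^{isH}(0,z)|^2=2s^2|\xi|^2$. Hence
$\xi\cdot\Sigma\xi=2\gamma^2|\xi|^2\int_0^\infty s^2e^{-\gamma s}ds
=4|\xi|^2/\gamma$.
\end{proof}

In high dimension the change of measure of Section~\ref{s:girsanov} extends
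to the whole time axis, and the comparison with the linear equation becomes
stronger.

\begin{theorem}\label{thm:scattering}
Let $d\geq3$ and let $U$ be any bounded potential. The laws of $\psi$ and of
$S_0(\cdot,0)\psi_0$ on $C([0,\infty);\ell^2)$ are equivalent. Almost surely
$\|\psi_t\|_\infty=O(t^{-d/4+\delta})$ for every $\delta>0$, and there is a
random $\psi_+\in\ell^2$ such that
\[
\lim_{t\to\infty}\|\psi_t-S_0(t,0)\psi_+\|=0 .
\]
\end{theorem}

\begin{proof}
Recall that $\|V_s\|^2\leq C\|n_s\|_\infty$. Since $d\geq3$,
estimate~\eqref{e:linsup} with $k$ large gives
\[
\E[Z_t\log Z_t]=\frac1{2\gamma}\,\E^{\mathbb Q_t}\mathcal E_t\leq C,
\]
uniformly in $t$ and $\psi_0$. So $Z$ is uniformly integrable, and under the
probability measure $\mathbb Q=Z_\infty\PP$ the process $\psi$ has the law of
the linear solution. By Jensen's inequality and Fatou's lemma,
\[
\log\PP(Z_\infty>0)=\log\E^{\mathbb Q}[Z_\infty^{-1}]
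\geq-\E[Z_\infty\log Z_\infty]\geq-C .
\]
The events $\{Z_\infty>0\}$ and $\{\mathcal E_\infty<\infty\}$ coincide
almost surely, and the second one is invariant under time shifts. By the
Markov property,
$\PP(\mathcal E_\infty<\infty\,|\,\mathcal F_t)\geq e^{-C}$ for all $t$. By
L\'evy's zero-one law the event has probability one. Hence $\PP$ and
$\mathbb Q$ are equivalent.

The bound on $\|\psi_t\|_\infty$ holds $\mathbb Q$-almost surely,
by~\eqref{e:linsup}, the Borel--Cantelli lemma and
Lemma~\ref{l:pathwise}\,\emph{i}. So it also holds $\PP$-almost surely. It
implies that $\|V_t\psi_t\|\leq C\|n_t\|_\infty$ is integrable in time.
Therefore
\[
S_0(t,0)^*\psi_t=\psi_0-i\int_0^tS_0(s,0)^*V_s\psi_s\,ds
\]
converges in $\ell^2$, and its limit is $\psi_+$.
\end{proof}

\begin{remark}
Let $d\leq2$, let $U$ be typical and suppose $F'(0)\neq0$, as for the cubic
equation. By Theorems \ref{thm:decay} and~\ref{thm:clt}, almost surely
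$\|V_t\|^2\geq c\sum_xn_t(x)^2\geq ct^{-d/2}$ for large $t$. Thus
$\mathcal E_\infty=\infty$ and $Z_\infty=0$, and the argument of
Theorem~\ref{thm:scattering} is not available. In these dimensions we do not
claim that the pathwise exponent $d/8$ of Theorem~\ref{thm:decay} is optimal;
we expect the optimal one to be $d/4$. The bound $t^{-d/2}$ on the mean
density is optimal in every dimension, by Theorem~\ref{thm:transport}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BFM}
D.~Barbato, F.~Flandoli, and F.~Morandin.
\newblock Uniqueness for a stochastic inviscid dyadic model.
\newblock {\em Proc. Amer. Math. Soc.}, 138:2607--2617, 2010.

\bibitem{BM}
D.~Barbato and F.~Morandin.
\newblock Stochastic inviscid shell models: well-posedness and anomalous
dissipation.
\newblock {\em Nonlinearity}, 26, 2013.

\bibitem{BBJS}
A.~B\'ejar-L\'opez, A.~Blaustein, P.-E. Jabin, and J.~Soler.
\newblock Longtime and chaotic dynamics in microscopic systems with singular
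interactions.
\newblock arXiv:2411.08614, 2024.

\bibitem{BDMMS}
E.~Bouin, J.~Dolbeault, S.~Mischler, C.~Mouhot, and C.~Schmeiser.
\newblock Hypocoercivity without confinement.
\newblock {\em Pure Appl. Anal.}, 2:203--232, 2020.

\bibitem{CKS}
E.~A. Carlen, S.~Kusuoka, and D.~W. Stroock.
\newblock Upper bounds for symmetric Markov transition functions.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 23:245--287, 1987.

\bibitem{DE}
C.~D'Errico, M.~Moratti, E.~Lucioni, L.~Tanzi, B.~Deissler, M.~Inguscio,
G.~Modugno, M.~B. Plenio, and F.~Caruso.
\newblock Quantum diffusion with disorder, noise and interaction.
\newblock {\em New J. Phys.}, 15:045007, 2013. arXiv:1204.1313.

\bibitem{EDJ}
M.~Ebrahimi, B.~Drossel, and W.~Just.
\newblock Dynamics of localized states in the stochastic discrete nonlinear
Schr\"odinger equation.
\newblock arXiv:2504.12130, 2025.

\bibitem{Fa}
A.~Faggionato.
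\newblock Stochastic homogenization of random walks on point processes.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 59, 2023.
arXiv:2009.08258.

\bibitem{FKS}
S.~Flach, D.~O. Krimer, and Ch. Skokos.
\newblock Universal spreading of wave packets in disordered nonlinear
systems.
\newblock {\em Phys. Rev. Lett.}, 102:024101, 2009.

\bibitem{FS}
J.~Fr\"ohlich and J.~Schenker.
\newblock Quantum Brownian motion induced by thermal noise in the presence of
disorder.
\newblock {\em J. Math. Phys.}, 57:023305, 2016.

\bibitem{HS}
H.~Haken and G.~Strobl.
\newblock An exactly solvable model for coherent and incoherent exciton
motion.
\newblock {\em Z. Physik}, 262:135--148, 1973.

\bibitem{KS}
Y.~Kang and J.~Schenker.
\newblock Diffusion of wave packets in a Markov random potential.
\newblock {\em J. Stat. Phys.}, 134:1005--1022, 2009.

\bibitem{KKFA}
G.~Kopidakis, S.~Komineas, S.~Flach, and S.~Aubry.
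\newblock Absence of wave packet diffusion in disordered nonlinear systems.
\newblock {\em Phys. Rev. Lett.}, 100:084103, 2008.

\bibitem{La}
D.~Lacker.
\newblock Hierarchies, entropy, and quantitative propagation of chaos for
mean field diffusions.
\newblock {\em Probab. Math. Phys.}, 4:377--432, 2023.

\bibitem{Le}
V.~Letizia.
\newblock Diffusive limit and Fourier's law for the discrete Schr\"odinger
equation.
\newblock arXiv:1712.03590, 2017.

\bibitem{MA}
R.~S. MacKay and S.~Aubry.
\newblock Proof of existence of breathers for time-reversible or Hamiltonian
networks of weakly coupled oscillators.
\newblock {\em Nonlinearity}, 7:1623--1643, 1994.

\bibitem{MP}
A.~Madhukar and W.~Post.
\newblock Exact solution for the diffusion of a particle in a medium with
site diagonal and off-diagonal dynamic disorder.
\newblock {\em Phys. Rev. Lett.}, 39:1424--1427, 1977.

\bibitem{Mi}
J.~K. Miller.
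\newblock On convergence to equilibrium for the Boltzmann hierarchy.
\newblock arXiv:2610.24089, 2026.

\bibitem{Na}
J.~Nash.
\newblock Continuity of solutions of parabolic and elliptic equations.
\newblock {\em Amer. J. Math.}, 80:931--954, 1958.

\bibitem{OE}
A.~A. Ovchinnikov and N.~S. \'Erikhman.
\newblock Motion of a quantum particle in a stochastic medium.
\newblock {\em Soviet Phys. JETP}, 40:733, 1974.

\bibitem{Sch}
J.~Schenker.
\newblock Diffusion in the mean for an ergodic Schr\"odinger equation
perturbed by a fluctuating potential.
\newblock {\em Comm. Math. Phys.}, 339:859--901, 2015.

\bibitem{STZ}
J.~Schenker, F.~Z. Tilocco, and S.~Zhang.
\newblock Diffusion in the mean for a periodic Schr\"odinger equation
perturbed by a fluctuating potential.
\newblock arXiv:1901.06598, 2019.

\end{thebibliography}

\end{document}
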